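\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ro}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\gp}{\mathfrak p}
\newcommand{\fg}{(\varphi,\Gamma)}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\res}{res}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem{definition}[subsection]{Definition}

\title{On the density of a single leaf of the infinite fern}
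\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be odd and let $X$ be the analytic space of lifts of a mod $p$ representation of ${\rm Gal}(\overline{\Q}_p/\Q_p)$ of any dimension $d$. The infinite fern shows that crystalline points are Zariski-dense in $X$ by assembling infinitely many trianguline families, each of codimension $d(d-1)/2$. We show that one family is enough: $X$ contains a polydisc of trianguline representations, of constant slopes, which is Zariski-dense. In particular the universal deformation becomes trianguline after an embedding of its coefficient ring in $\mathbb C_p$.

The proof is local, and applies to arbitrarily small neighbourhoods of a generic crystalline point. It rests on an asymptotic formula for large slopes in rank $2$, which forces families of large slope to have infinite degree over small discs of weights.
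\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ be an odd prime and $L$ a finite extension of $\Q_p$, with ring of integers $\OO_L$ and residue field $\mathbb F$. Fix any continuous representation
$$\bar\rho:{\rm Gal}(\overline{\Q}_p/\Q_p)\longrightarrow{\rm GL}_d(\mathbb F).$$
Let $R$ be its universal framed deformation ring and $X$ the rigid generic fibre of ${\rm Spf}\,R$. By B\"ockle, Iyengar and Pa\v sk\=unas \cite{BIP1}, $R$ is an $\OO_L$-flat normal domain and $X$ is irreducible of dimension $2d^2$.

The crystalline points are Zariski-dense in $X$. Under hypotheses on $\bar\rho$ this is due to Colmez \cite{Co} and Kisin \cite{Ki2} for $d=2$, and to Chenevier \cite{Ch2} for all $d$. After work of Nakamura \cite{Na} and Iyengar \cite{Iy}, it was proved for all $\bar\rho$ and all $p$-adic fields in \cite{BIP2}. These proofs use a local form of the infinite fern of Gouv\^ea and Mazur \cite{GM}. Call a \emph{leaf} a closed polydisc $F$, embedded in $X$ as a locally closed subspace of codimension $d(d-1)/2$, over which the $\fg$-module of the universal representation is a successive extension of rank one modules $\Ro_F(\delta_1),\dots,\Ro_F(\delta_d)$. A generic crystalline point lies on $d!$ leaves, each of which contains further crystalline points, and density comes from repeating this construction indefinitely. Our main result is that a single leaf suffices.

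\medskip
{\bf Theorem A:} {\it After a finite extension of $L$, there is a leaf $F\subset X$ whose crystalline points are Zariski-dense in $X$.}
\medskip

Thus $F$ is locally defined by $d(d-1)/2$ equations, yet no nonzero analytic function on $X$ vanishes on it. The numbers $\val(\delta_i(p))$ are constant on a leaf, and we obtain the following.

\medskip
{\bf Corollary:} {\it
\begin{itemize}
\item[(i)] There are rational numbers $s_1,\dots,s_d$ such that the crystalline lifts of $\bar\rho$ whose Hodge--Tate weights $h_1<\dots<h_d$ and Frobenius eigenvalues $\varphi_i$ satisfy $\val(\varphi_i)=h_i+s_i$ for all $i$ are Zariski-dense in $X$.
\item[(ii)] One irreducible component of the trianguline variety of \cite{BHS} has Zariski-dense image in $X$.
\item[(iii)] There is a continuous injection $R\rightarrow\OO_{\mathbb C_p}$ along which the universal deformation of $\bar\rho$ becomes trianguline.
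\end{itemize}}
\medskip

Other small sets are known to be dense in ${\rm Spec}\,R$, notably potentially crystalline points of fixed weight and unbounded conductor (Hellmann--Schraen \cite{HS}, Emerton--Pa\v sk\=unas \cite{EP}). They do not lie in one quasi-compact family. The results closest to ours concern $d=2$. Liu, Wan and Xiao \cite{LWX} show, for definite quaternion algebras, that non-ordinary components of the eigencurve have infinite degree over weight space. Liu, Truong, Xiao and Zhao \cite{LTXZ} go much further for generic reducible $\bar\rho$. In rank $2$ a leaf is a hypersurface, so infinite degree is essentially the same as density. For $d\geq3$ it gains only one dimension out of $d(d-1)/2$. Moreover these results use the whole weight space, whereas the rank $2$ subquotients of a leaf range over an uncontrollably small region. We therefore prove a statement in which the ambient space may be as small as one likes. The terms are defined in \S\ref{leaves}; a crystalline point with $\varphi_i/\varphi_j\notin p^{\Z}$ for $i\neq j$, with any refinement, is a marked point.

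\medskip
{\bf Theorem B:} {\it Let $D$ be a versal family of $\fg$-modules of rank $d$ over a smooth connected affinoid $Y$. If $Y$ has a marked point, then it has a marked point whose leaf is Zariski-dense in $Y$.}
\medskip

The proof has three steps.
\begin{itemize}
\item[(a)] At a crystalline point of a leaf one can exchange two consecutive Frobenius eigenvalues. The resulting \emph{twin} leaf has a very large slope if the corresponding gap between the weights is very large.
\item[(b)] A leaf and its twins are hypersurfaces in a common smooth space, and a twin of very large slope is Zariski-dense in that space.
\item[(c)] Take a leaf whose Zariski closure $Z$ has maximal dimension. By induction, $Z$ contains the locus where any proper part of the flag deforms. Three such loci already span the tangent space.
\end{itemize}
The tangent computation in (c) is a variant of Chenevier's transversality theorem \cite{Ch1}. Most of the work goes into (b), which is the following statement (Theorem \ref{thmC}).

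\medskip
{\bf Theorem C:} {\it Consider a versal family of rank $2$ near a generic non-split crystalline point. On a sufficiently small polydisc $U$ around this point, every branch of codimension one of the finite slope locus which contains a point of large enough slope is Zariski-dense in $U$.}
\medskip

Here is the idea. An eigenvector of $\varphi$ and $\Gamma$ has an \emph{index} $n\in\Z$, its winding number along a fixed annulus, which is locally constant while the weight $u$ stays away from $\Z_p$. Its slope is $c(u)n+o(n)$, where $c(u)$ is an explicit, strictly decreasing function of the distance from $u$ to $\Z_p$. On a branch which is finite over a disc of weights the sum of the slopes is constant, so the indices cannot all be large. A branch of large slope must then have infinite degree, and hence is dense.

The slope formula is a counterpart, in small discs, of the proportionality between slopes and valuations of weights in \cite{LWX}. A different obstruction to constant slope on large discs was found by Bergdall \cite{Be}. The estimates of \S\ref{rankone} and the use of exponents on an annulus are in the spirit of Robba \cite{Ro} and Christol--Mebkhout \cite{CM}. The idea of studying a point of infinite slope through the expansion at a zero of $t$ (\S\ref{noinf}) comes from Diao and Liu \cite{DL}.

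We do not prove that \emph{every} sufficiently non-ordinary leaf is dense (Conjecture \ref{conj}). Nor do we treat $p=2$ or base fields other than $\Q_p$.

\tableofcontents

\section{$\fg$-modules on closed annuli}

\subsection{Some rings and operators}
We normalize $|p|=1/p$ and put $\omega=p^{-1/(p-1)}$. We write $\lg$ for the real logarithm to base $p$, and $\val=-\lg|\cdot|$. Radii lie in $p^\Q$, points have values in $\overline{\Q}_p$, and $L$ is enlarged whenever convenient.

For a closed interval $J\subset(0,1)$, let $\cE^J$ be the ring of analytic functions on the annulus $|T|\in J$. For $\rho\in J$, let $|\cdot|_\rho$ be the Gauss norm and $\cK_\rho$ the completion of ${\rm Frac}\,\cE^J$ for this norm. The function $\sigma\mapsto\lg|f|_{p^\sigma}$ is convex, and the jumps of its slope count the zeros of $f$. The Robba ring is $\Ro$, with the usual actions of $\varphi$, $\psi$ and $\Gamma=\Z_p^\times$. Put
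$$t=\log(1+T),\qquad\partial=(1+T)\frac d{dT},\qquad\nabla=t\partial .$$
Write $J_m=\{\rho^{1/p^m}:\rho\in J\}$. If $J\subset(\omega^p,1)$, then $|\varphi(f)|_{\rho^{1/p}}=|f|_\rho$ and
\begin{equation}\label{dec}
\cE^{J_1}=\bigoplus_{i=0}^{p-1}(1+T)^i\varphi(\cE^J),\qquad
\cK_{\rho^{1/p}}=\bigoplus_{i=0}^{p-1}(1+T)^i\varphi(\cK_\rho),
\end{equation}
with projections of norm at most $p$.

\subsection{Families and their cohomology}\label{recall}
Families of $\fg$-modules over affinoids are meant in the sense of \cite{KPX}. Such a family $D$ is defined on some interval $[\rho_0,1)$, and $D^J$ denotes its restriction to $J$. A vector with $\varphi(v)=\alpha v$ is defined on all of $[\rho_0,1)$, because $v=\alpha\psi(v)$. The Lie algebra of $\Gamma$ acts on $D$ by an operator $\nabla$, whose eigenvalues on $D/tD$ are the \emph{Sen weights}. The weight of $\Ro(\delta)$ is $\delta'(1)$. Let $\iota$ be the identity character of $\Q_p^\times$ and $\chi=\iota|\iota|$. We use the following results.
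\begin{itemize}
\item[(F1)] The cohomology of a family of rank $n$ is computed by a complex of finite projective modules in degrees $0,1,2$, of Euler characteristic $-n$, compatibly with base change \cite[\S4.4]{KPX}.
\item[(F2)] A family of rank one is locally of the form $\Ro(\delta)$, for a unique family of characters $\delta$ \cite[Thm. 6.2.14]{KPX}.
\item[(F3)] Over a field, $H^0(\Ro(\delta))=0$ unless $\delta=\iota^{-i}$, and $H^2(\Ro(\delta))=0$ unless $\delta=\chi\iota^i$, with $i\geq0$. The eigenvectors of $\fg$ in $\Ro$ are the scalar multiples of the $t^i$, and the nonzero $\fg$-submodules of $\Ro(\delta)$ are the $t^i\Ro(\delta)$. The module $\Ro(\delta)/t$ has no cohomology if $\delta$ has nonzero weight, and has nonzero $H^0$ if $\delta$ is trivial on $\Z_p^\times$ \cite{Co,Li}.
\end{itemize}
For a point $x$ of the base $Y$, we write $\KS:T_xY\rightarrow H^1(\ad D_x)$ for the map which sends a tangent vector to the class of the associated first order deformation.

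The next lemma is due to Colmez \cite{Co}.

\begin{lemma}\label{twin}
Let $E$ be a non-split extension of $\Ro(\delta_2)$ by $\Ro(\delta_1)=\Ro v_1$. Assume that $\delta_i=\iota^{k_i}$ on $\Z_p^\times$, that $k=k_1-k_2>0$, and that $\delta_1(p)/\delta_2(p)\notin p^\Z$. Then $E$ has a saturated submodule $\Ro v_2\simeq\Ro(\iota^k\delta_2)$, and $v_1\wedge v_2$ generates $t^k\det E$.
\end{lemma}

\begin{proof}
Put $\delta=\delta_1/\delta_2$. By (F3), $t^{-k}\Ro(\delta)/\Ro(\delta)$ has nonzero $H^0$ and $t^{-k}\Ro(\delta)$ does not. So the line $H^1(\Ro(\delta))$ maps to zero in $H^1(t^{-k}\Ro(\delta))$, and $t^k\Ro(\delta_2)$ lifts to a submodule $\Ro v_2$. If its saturation is $t^{-j}\Ro v_2$, then $k_1-j$ is a Sen weight of $E$. Hence $j=0$ or $j=k$, and $j=k$ would split $E$.
\end{proof}

\subsection{The critical radius of a weight}\label{rankone}
Let $\gamma\in\Gamma$ be the element $1+p$. For $|\kappa|\leq1$, let $\br\kappa$ be the scalar $(1+p)^\kappa$. Assume $\kappa\notin\Z_p$ and define $g(\kappa)$ and $\tau(\kappa)$ by
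$$\lg g(\kappa)=\int_{\Z_p}\lg|\kappa-a|\,da=\int_{\Z_p}\lg\max({\rm dist}(\kappa,\Z_p),|a|)\,da,
\qquad\tau(\kappa)^p=\frac{g(\kappa)}p .$$
Both are strictly increasing functions of ${\rm dist}(\kappa,\Z_p)$. We have $\omega<g(\kappa)\leq1$ and $\omega<\tau(\kappa)\leq p^{-1/p}$. Put $P_N(Y)=Y(Y-1)\cdots(Y-N+1)$. Since $a\mapsto|\kappa-a|$ is periodic, $|P_N(\kappa)|=g(\kappa)^N$ when $N$ is a large power of $p$, and $|P_N(\pm\kappa)|=O(g(\kappa)^N)$ for all $N$.

The operators below act on $\cE^J$ and on the $\cK_\rho$ for $\rho\in J$. We say that such an operator is \emph{invertible on $J$} if it is bijective on all these spaces and the norm of its inverse on $\cK_\rho$ is bounded independently of $\rho$. This holds for $1+S$ as soon as $\sup_\rho\|S^N\|_\rho<1$ for some $N$.

\begin{prop}\label{invert}
Let $J\subset(p^{-1},p^{-1/(p-1)^2})$ be a closed interval which does not contain $\tau(\kappa)$. Then $\gamma-\br\kappa$ is invertible on $J_m$ for every $m\geq0$.
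\end{prop}

\begin{proof}
Write $g=g(\kappa)$, $\tau=\tau(\kappa)$, and suppose first that $m=0$. Since $\gamma(T)-T=(1+T)\varphi(T)$, Taylor's formula gives
\begin{equation}\label{gamma}
\|\gamma-1\|_\rho\leq\max(p^{-1},\rho^{p-1})<\min(\omega,\rho)\qquad(\rho\in J).
\end{equation}
Therefore $\gamma=\exp(\log(1+p)\nabla)$, and $\gamma-\br\kappa$ is the product of $\nabla-\kappa$ with an invertible operator. It suffices to invert $\nabla-\kappa$.

We have $P_N(\nabla)=t^N\partial^N$, and $\|\partial^N\|_\rho\leq\max_{j\leq N}|j!|\rho^{-j}\leq pN\max(1,\omega/\rho)^N$. For $\rho\leq\omega^{1/p}$ we also have $|t|_\rho=\max(\rho,p\rho^p)$. Hence, for $N\geq1$,
\begin{equation}\label{binom}
\|P_N(\nabla)\|_\rho\leq pN\max(\omega,p\rho^p)^N .
\end{equation}
On any closed interval in $(0,\tau)$, this is less than $|P_N(\kappa)|$ when $N$ is a large power of $p$. Then $P_N(\nabla)-P_N(\kappa)$ is invertible, and so is its factor $\nabla-\kappa$.

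Suppose now that $J$ lies above $\tau$. Then $J=J'_1$ with $J'\subset(g/p,\omega)$. On the $i$-th summand of \eqref{dec}, $\nabla-\kappa$ acts as $\nabla-\kappa+it/p$ does on $J'$. The case $i=0$ has just been treated. On $J'$ the function $t$ is a unit with $|t|_\rho=\rho$, so for $i\neq0$ the operator is $(it/p)(1+S)$, where
$$S^N=\Big(\frac p{it}\Big)^NP_N(\nabla-\kappa)=\Big(\frac p{it}\Big)^N\sum_{j=0}^N\binom NjP_{N-j}(-\kappa)P_j(\nabla).$$
By \eqref{binom}, $\|S^N\|_\rho=O\big(N(g/p\rho)^N\big)$, which tends to $0$ uniformly on $J'$. This settles $m=0$.

For $m\geq1$ we use induction and the decomposition \eqref{dec} into the image of $\varphi$ and the kernel of $\psi$. Only the kernel remains, and we treat it in the usual way (compare \cite[\S2]{Ch2}). It is the direct sum of the $(1+T)^i\varphi^m(\cE^J)$ for $0<i<p^m$ prime to $p$, and similarly for the fields. Put $\gamma'=\gamma^{p^{m-1}}=1+p^mb$, with $b\in\Z_p^\times$. On the $i$-th summand, $\gamma'-\br\kappa^{p^{m-1}}$ acts as
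$$\big((1+T)^{ib}-1\big)+(1+T)^{ib}(\gamma'-1)+\big(1-\br\kappa^{p^{m-1}}\big)$$
does on $J$. The first term is a unit of norm $\rho$, and the other two have smaller norm, by \eqref{gamma} and $\rho>p^{-1}$. So this operator is invertible, and so is its factor $\gamma-\br\kappa$.
\end{proof}

\section{Eigenvectors of large slope in rank $2$}

\subsection{The finite slope locus}\label{setup}
Let $D$ be a family of rank $2$ over a smooth affinoid $B$, and let $x\in B(L)$. We assume that $D_x$ is as in Lemma \ref{twin}, and that $\KS$ is surjective at $x$. We shrink $B$ around $x$ freely. The Sen weights are then analytic functions $\kappa_1,\kappa_2$ with $\kappa_i(x)=k_i$. For $(y,\alpha)\in B\times\Gm$, define a character $\delta_{y,\alpha}$ by
$$\delta_{y,\alpha}(p)=\alpha,\qquad\delta_{y,\alpha}(a)=a^{k_1}\exp\big((\kappa_1(y)-k_1)\log a\big)\quad(a\in\Z_p^\times).$$
Let $\cS$ be the set of $(y,\alpha)$ such that $D_y$ has a nonzero eigenvector of character $\delta_{y,\alpha}$. By (F1) it is Zariski-closed in $B\times\Gm$. The \emph{slope} of $(y,\alpha)$ is $s=\val(\alpha)$.

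\begin{thm}\label{thmC}
There are a polydisc neighbourhood $U$ of $x$ and a number $s_0$ with the following property. The space $\cS\cap(U\times\Gm)$ has dimension at most $\dim U-1$, and each of its irreducible components of dimension $\dim U-1$ which contains a point of slope $>s_0$ has Zariski-dense image in $U$.
\end{thm}

Twisting $D$ by a family of characters which is trivial at $x$ only multiplies $\alpha$ by a unit. By (F2) we may therefore assume that $\det D$ is constant, with basis $\varpi$ of character $\delta_1\delta_2$. The image of $\KS$ now consists of the classes of trace zero. Write
$$\kappa_1=k_1+u,\qquad\kappa_2=k_2-u,\qquad\kappa=\kappa_2-\kappa_1=-k-2u .$$
We may assume $|u|<|k|$, so that $\kappa$ is a unit on $B$.

Fix radii $p^{-1}<r<r'<p^{-p/(p-1)^2}$, which is possible as $p\geq3$. The interval $[r,r'^{1/p}]$ is contained in the range of Proposition \ref{invert}, and $r'<\omega<\tau(\kappa)<r^{1/p}$ whenever $\kappa\notin\Z_p$. Put $r_j=r^{1/p^j}$. Choose $m$ such that $D$ is defined on $[r_{m-1},1)$, and put
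$$A=[r,r']_m,\qquad A'=[r,r']_{m+1},\qquad\rho_1=\omega^{1/p^m},\qquad q=p^m .$$
The function $t$ has no zeros on the annuli $A$ and $A'$, and has $q$ zeros inside $A$. Its zeros between $A$ and $A'$ have absolute value $\rho_1$.

After shrinking $B$, the module $D^{[r_{m-1},r_{m+3}]}$ is free. A basis defines norms $|\cdot|_\rho$ on all the $D_y$. Below, $C$ and $O(1)$ denote constants, and $c$ a positive constant, which may change from line to line but never depend on the point of $\cS$.

\subsection{Growth of an eigenvector}
For $v\neq0$ in $D_y$ with $\varphi(v)=\alpha v$, consider the convex function $\ell(\sigma)=\lg|v|_{p^\sigma}$. The matrix of $\varphi$ and its inverse are bounded, so
\begin{equation}\label{frob}
\ell(\sigma/p)=\ell(\sigma)+\val(\alpha)+O(1).
\end{equation}

\begin{lemma}\label{growth}
Let $(y,\alpha)\in\cS$ have slope $s$ and eigenvector $v$.
\begin{itemize}
\item[(i)] We have $s\geq-C$, and the slopes of $\ell$ over $[r_m,r_{m+2}]$ are $O(1+|s|)$.
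\item[(ii)] If $\Ro v$ is not saturated, then $j+\kappa(y)=0$ for an integer $j$ with $1\leq j\leq s+C$.
\item[(iii)] If $\kappa(y)\notin\Z$, then $y$ determines $\alpha$, and determines $v$ up to a scalar.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{frob}, $\ell$ increases by $s+O(1)$ over each interval $[r_j,r_{j+1}]$. The logarithmic lengths of these intervals decrease by a factor $p$ at each step. Convexity gives $s+O(1)\leq p(s+O(1))$, and also the bound on the slopes. This argument applies to any eigenvector of $\varphi$.

In (ii), the saturation is generated by some $t^{-j}v$. Its weight $\kappa_1-j$ must be $\kappa_2$, and its slope $s-j$ is at least $-C$.

In (iii), let $v'$ be an eigenvector for $(y,\alpha')$. If $v\wedge v'\neq0$, it is a scalar multiple of some $t^j\varpi$, so $2\kappa_1=\kappa_1+\kappa_2+j$, which is excluded. Thus $v$ and $v'$ generate the same saturated submodule, and (F3) concludes.
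\end{proof}

\begin{lemma}\label{split}
Assume moreover that $\kappa=\kappa(y)\notin\Z_p$. Let $J\subset[r,r'^{1/p}]$ be a closed interval which does not contain $\tau(\kappa)$. Then there is $w\in D_y^{J_m}$ with $v\wedge w=\varpi$ and $\nabla w=\kappa_2w$. Over $J_m$, the function $\ell$ differs from an affine function by a quantity bounded in terms of $J$ and $\kappa$ only.
\end{lemma}

\begin{proof}
As $\Ro v$ is saturated, there is $w_0$ with $v\wedge w_0=\varpi$. For any such $w_0$, the vector $(\gamma-\br{\kappa_2})w_0$ is a multiple of $v$. Moreover
$$(\gamma-\br{\kappa_2})(fv)=\br{\kappa_1}\big((\gamma-\br\kappa)f\big)v .$$
By Proposition \ref{invert} we can correct $w_0$ to a vector $w$ with $\gamma w=\br{\kappa_2}w$.

Fix $\rho\in J_m$. Dividing a basis vector by the larger coordinate of $v$ produces a meromorphic vector $w_\rho$ with $v\wedge w_\rho=\varpi$ and $|w_\rho|_\rho\leq C/|v|_\rho$. Write $w=w_\rho+fv$. The displayed formula gives $|(\gamma-\br\kappa)f|_\rho\leq C/|v|_\rho^2$. Proposition \ref{invert}, now applied to $\cK_\rho$, gives the same bound for $|f|_\rho$, with a constant depending on $J$ and $\kappa$. So $|v|_\rho|w|_\rho$ is bounded above. It is bounded below because $v\wedge w=\varpi$. Two convex functions with bounded sum both stay at bounded distance from their chords.
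\end{proof}

\subsection{The residue along an annulus}
With the notation of Lemma \ref{twin}, put $e_i=t^{-k_1}v_i$. These vectors form a $\Gamma$-invariant basis of $D_x[1/t]$. In this basis $\varphi$ has a diagonal matrix $\Phi$, whose entries have ratio $\xi\neq1$.

Let $V\in T_xB$, and let $\tilde D$ be the associated deformation of $D_x$ over $L[\varepsilon]$. Lift $e=(e_1,e_2)$ to a basis $\tilde e$ of $\tilde D[1/t]$ and write $\nabla\tilde e=\varepsilon\,\tilde eM$. Another lift changes $M\,dt/t$ by an exact form. So the residue along the annulus $A$,
$$\Theta(V)=\res_A(M\,dt/t)\in M_2(L),$$
is a well defined linear function of $V$. It has trace zero because $\det D$ is constant.

\begin{lemma}\label{nondeg}
We have $du\neq0$ at $x$, and there is $V\in T_xB$ with $du(V)=0$ and $\det\Theta(V)\neq0$.
\end{lemma}

\begin{proof}
For $i=1,2$ we have $H^2(\Hom(D_x/\Ro v_i,\Ro v_i))=0$. So there is a first order deformation with constant determinant in which $\Ro v_i$ deforms, with weight $k_1+\varepsilon$. Let $V_i$ be a tangent vector which induces it. Then $du(V_i)=1$ and $\Theta(V_i)e_i=qe_i$. For $V=V_1-V_2$ we obtain $du(V)=0$ and
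$$\Theta=\Theta(V)=\begin{pmatrix}2q&\beta\\ \beta'&-2q\end{pmatrix}$$
for some $\beta,\beta'$. Let $\Theta'$ be the residue of $M\,dt/t$ along $A'$. As $\varphi$ commutes with $\nabla$, the forms $M\,dt/t$ and $\Phi\,\varphi^*(M\,dt/t)\,\Phi^{-1}$ differ by an exact form. Hence $\Theta'=p\,\Phi\Theta\Phi^{-1}$.

We claim that $\Theta'-\Theta$ is nilpotent. It is the sum of the residues at the zeros of $t$ of absolute value $\rho_1$. At these points $v_1$ and $v_2$ both span the eigenline of $\nabla$ of eigenvalue $k_1$. Their ratio $\lambda$ is invariant under $\Gamma$, so it is a constant in $L$. The vector $v_2-\lambda v_1$ vanishes at these points, and to order exactly $k$, since its leading term must have weight $k_2$. Put $f_1=e_1$ and $f_2=e_2-\lambda e_1$. Then $(t^{k_1}f_1,t^{k_2}f_2)$ is a basis of $D_x$ near each of these points. Use a lift of this basis to compute the residue. In the basis $(f_i)$, the entries of $M$ become $t^{k_i-k_j}M'_{ij}$ with $M'$ holomorphic, and the $M'_{ii}$ vanish at the point because $du(V)=0$. So all the residues are strictly lower triangular in the same basis $(f_i)$. This proves the claim, which reads
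$$(p-1)^2(2q)^2+(p\xi-1)(p\xi^{-1}-1)\beta\beta'=0 .$$
If $\det\Theta=0$, then $\beta\beta'=-(2q)^2$. This gives $\xi+\xi^{-1}=2$, contrary to $\xi\neq1$.
\end{proof}

\subsection{The index and the slope}
Choose coordinates $y=(u,z,b)$ centred at $x$, where $b$ is a tuple and $\partial/\partial z$ is proportional to $V$. We view $\Theta$ as a linear function of $y$, and scale $z$ so that $\det\Theta(0,z,0)=-z^2$. Fix $\eta<1$ in $p^\Z$ so small that, for every $\varrho$, we have $|\det\Theta(y)+z^2|<\varrho^2$ on the polydisc
$$U=\{|z|\leq\varrho,\ |u|\leq\eta\varrho,\ |b|\leq\eta\varrho\}.$$
We take $\varrho\in p^{\Z+1/2}$ small, and from now on $\cS$ denotes its restriction to $U$. Consider the annulus of weights
$$\cW=\{p^{-1/4}\eta\varrho\leq|u|\leq\eta\varrho\}.$$
No $u\in\cW$ has integral valuation. So ${\rm dist}(\kappa,\Z_p)=|u|$ on $\cW$.

Let $\theta=T\,d/dT$, acting on $D^A$ as $(\theta t/t)\nabla$. Lift $e$ to a basis of $D$ over $B$, on an annulus slightly larger than $A$. The matrix of $\theta$ vanishes at $y=0$, and its linear part in $y$ has constant term $\Theta(y)$. The other terms of the linear part are of the form $\theta G$, so a change of basis by $1-G$ removes them. We get a basis of $D^A$ in which the matrix of $\theta$ is $\Theta(y)+O(\varrho^2)$ on $U$. Here, and in the next proof, constants are independent of $\varrho$.

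On $A$ we may write $t=c_0T^qt_0$, with $c_0$ constant and $|t_0-1|<1$. For a point of $\cS$ with eigenvector $v$, put $v^\flat=t^{-k_1}t_0^{-u}v$. Then $\theta v^\flat=qu\,v^\flat$. Write $v^\flat=\sum_jv_{(j)}T^j$ in the basis just constructed. As a column vector it satisfies
\begin{equation}\label{fourier}
|(\theta+\Theta(y)-qu)v^\flat|_\rho\leq C\varrho^2|v^\flat|_\rho\qquad(\rho\in A).
\end{equation}

\begin{lemma}\label{index}
For $\varrho$ small enough, the following hold.
\begin{itemize}
\item[(i)] $|z|<\varrho$ on $\cS$.
\item[(ii)] At a point of $\cS$ with $u\in\cW$, there is an integer $n$ such that $|v_{(n)}|\rho^n>|v_{(j)}|\rho^j$ for all $j\neq n$ and all $\rho\in A$. We call $n$ the index of the point.
\item[(iii)] The index is constant on any smooth connected affinoid curve mapping to $\cS$ with $u$ in $\cW$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\rho\in A$ and $j_0$ with $|v_{(j_0)}|\rho^{j_0}=|v^\flat|_\rho$. By \eqref{fourier}, the matrix $j_0-qu+\Theta(y)$ multiplies the norm of $v_{(j_0)}$ by at most $C\varrho^2$. As $\Theta(y)=O(\varrho)$, this gives first $j_0-qu=O(\varrho)$, and then
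\begin{equation}\label{quant}
(j_0-qu)^2+\det\Theta(y)=O(\varrho^3).
\end{equation}
If $|z|=\varrho$, then $|\det\Theta(y)|=\varrho^2$. As $|qu|<\varrho$, we get $|j_0|=\varrho$. This is impossible, since $\varrho\notin p^\Z$.

Now let $u\in\cW$. Then $|j-qu|\geq c\varrho$ and $|j-2qu|\geq c\varrho$ for every integer $j$. By \eqref{quant}, $\Theta(y)$ has eigenvalues $\pm h$ with $h=qu-j_0+O(\varrho^2)$, and the projectors $(1\pm\Theta(y)/h)/2$ are bounded. Let $v_+,v_-$ be the coordinates of $v^\flat$ in a basis of eigenvectors of norm $1$. The operator $\theta-h-qu$ multiplies each monomial $T^j$ by a scalar of absolute value at least $c\varrho$. So \eqref{fourier} gives $|v_-|_\rho\leq C\varrho|v_+|_\rho$ on $A$.

Take $w$ from Lemma \ref{split} for $J=[r,r']$, and put $w^\flat=t^{-k_2}t_0^uw$. Then $\theta w^\flat=-qu\,w^\flat$, and the same argument gives $|w_+|_\rho\leq C\varrho|w_-|_\rho$. Now $v_+w_--v_-w_+$ is a unit of $\cE^A$, and its second term is smaller than its first at every radius. So $v_+w_-$ is a unit, and hence so is $v_+$. The dominant monomial $T^n$ of $v_+$ satisfies (ii), as $v_-$ is smaller.

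For (iii), use (F1). Over a smooth curve, $H^0(D(\delta_{y,\alpha}^{-1}))$ is the kernel of a map of vector bundles which is nowhere injective. It is therefore a nonzero subbundle. So $v$ can be chosen, locally on the curve, as an analytic family of nonzero vectors. The loci where a given $|v_{(n)}|\rho^n$ is maximal then form a finite covering by rational subdomains. They are pairwise disjoint by (ii).
\end{proof}

We fix $\varrho$ from now on. For $u\in\cW$ put
$$c(u)=-(p-1)p^{-m}\lg\tau(\kappa).$$
This is a positive, strictly decreasing function of $|u|$.

\begin{prop}\label{slope}
Fix $u\in\cW$ and $\epsilon>0$. There is a constant $C$ such that every point of $\cS$ of weight $u$, slope $s$ and index $n$ satisfies
$$n\geq-C,\qquad|s-c(u)n|\leq\epsilon|n|+C .$$
\end{prop}

\begin{proof}
Up to $O(1)$, the function $\ell$ is affine of slope $n$ over $A$, by Lemma \ref{index}. By \eqref{frob} it is, up to $O(1)$, affine of slope $pn$ over $A'$. Convexity gives $n\geq-C$.

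Put $\sigma_0=\lg r_m$ and $\sigma_*=p^{-m}\lg\tau(\kappa)$, and let $\epsilon'>0$ be small. Apply Lemma \ref{split} on both sides of $\sigma_*$. It shows that $\ell$ is, up to a bounded function, affine of slope $n$ on $[\sigma_0,\sigma_*-\epsilon']$ and of slope $pn$ on $[\sigma_*+\epsilon',\sigma_0/p]$. The bounds depend on $u$ and $\epsilon'$. By convexity, the mean slope on the remaining interval lies between $n-C$ and $pn+C$. Therefore $\ell(\sigma_0/p)-\ell(\sigma_0)$ differs from
$$n(\sigma_*-\sigma_0)+pn(\sigma_0/p-\sigma_*)=c(u)n$$
by at most $p\epsilon'|n|+C$. We conclude by \eqref{frob}.
\end{proof}

\subsection{The slope does not become infinite at a puncture}\label{noinf}
The next statement is a local form of the properness theorem of \cite{DL}. We give a quantitative proof, which allows the limiting weight to be a Liouville number.

\begin{prop}\label{proper}
Let $\Delta$ be the closed unit disc, with coordinate $\zeta$. Let $y:\Delta\rightarrow U$ be a morphism along which $u$ is not constant, and let $\alpha\in\OO(\Delta)$. If $(y(\zeta),\alpha(\zeta))\in\cS$ for all $\zeta\neq0$, then $\alpha(0)\neq0$.
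\end{prop}

\begin{proof}
Suppose that $\alpha$ vanishes to order $n_0\geq1$ at $0$, and put $\kappa_0=\kappa(y(0))$. After shrinking and rescaling $\Delta$, both $\alpha$ and $\kappa-\kappa_0$ are powers of $\zeta$ times units, and $|\kappa-\kappa_0|\leq|\zeta|$. In particular $s=n_0\val(\zeta)+O(1)$.

\emph{The formal eigenvector.} Let $T_0$ be a zero of $t$ with $|T_0|=\rho_1$, and put $S=T-T_0$. Near $T_0$, the equation $\nabla v=\kappa_1v$ has the form
$$S\frac{dv}{dS}+\sum_{i\geq0}M_iS^iv=0,\qquad M_i\in M_2(\OO(\Delta)),\quad|M_i|\leq C^{i+1},$$
where $M_0$ has eigenvalues $0$ and $\kappa$. Let $a_0$ generate $\ker M_0$. There is a unique formal solution $\sum a_NS^N$ with meromorphic coefficients and constant term $a_0$. Since $\det(N+M_0)=N(N+\kappa)$, induction shows that
\begin{equation}\label{taylor}
a_N\prod_{j=1}^Nj(j+\kappa)\ \text{ is holomorphic on $\Delta$, of norm at most }C^{N+1}.
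\end{equation}
At most one factor $j+\kappa$ vanishes at $\zeta=0$. After multiplying the solution by a suitable nonnegative power of $\zeta$, we may therefore assume that all the $a_N$ are regular at $0$, and that $a_{N_1}(0)\neq0$ for some $N_1$.

\emph{A long annulus.} Let $K$ be a large integer. There are arbitrarily large integers $\Lambda$ such that
$$|j+\kappa_0|\geq p^{-\Lambda}\quad\text{for all }1\leq j\leq K^2\Lambda\text{ with }j+\kappa_0\neq0 .$$
Otherwise there would be an offending $j_\Lambda$ for every large $\Lambda$. The congruence $j_\Lambda\equiv j_{\Lambda+1}\bmod p^\Lambda$ would make this sequence stationary, and then $j_\Lambda+\kappa_0=0$. Fix such a $\Lambda\geq N_1$. The constants below are independent of $K$ and $\Lambda$.

For $1\leq j\leq K^2\Lambda$, the function $j+\kappa$ has no zero with $2\Lambda\leq\val(\zeta)<\infty$. So $a_N$ is holomorphic on the disc $\val(\zeta)\geq2\Lambda$ for $N\leq K^2\Lambda$. Consider the annulus $2\Lambda\leq\val(\zeta)\leq K\Lambda$. Its ring of functions is principal, so as in Lemma \ref{index}(iii) there is an analytic family $v$ of nonzero eigenvectors over it. On this annulus $s\leq CK\Lambda$. For $K$ large, Lemma \ref{growth}(ii) shows that $\Ro v$ is saturated at every point. Hence $v(T_0)$ is a unit multiple of $a_0$, and we can normalize $v$ so that its expansion at $T_0$ is $\sum a_NS^N$.

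Let $\ell(\lambda,\rho)$ be the logarithm $\lg$ of the supremum of $|v|$ on $\val(\zeta)=\lambda$, $|T|=\rho$. Put $\rho_2=\rho_1^{1/p}$, so that $r_m<\rho_1<\rho_2<r_{m+2}$. We prove three estimates.

(1) \emph{We have $\ell(K\Lambda,\rho_1)\geq-C$.} Indeed $|v|_{\rho_1}\geq|a_{N_1}|\rho_1^{N_1}$, and $a_{N_1}(0)\neq0$.

(2) \emph{We have $\ell(2\Lambda,\rho_2)\leq C\Lambda$.} Fix $\zeta$ of valuation $2\Lambda$, and take a coordinate of $v$ of maximal norm at $\rho_1$. By Lemma \ref{growth}(i) it has at most $C\Lambda$ zeros on $|T|=\rho_1$. Its norm is thus attained by a Taylor coefficient at $T_0$ of order $N\leq C\Lambda$, and $|v|_{\rho_1}\leq|a_N(\zeta)|$. For $K$ large we have $N\leq K^2\Lambda$. Let $j_1\leq N$ minimize $|j_1+\kappa|$. Then $|j_1+\kappa|\geq p^{-C\Lambda}$ and $|j+\kappa|\geq|j-j_1|$ for all $j\leq N$. So the product in \eqref{taylor} has absolute value at least $\omega^{2N}p^{-C\Lambda}$, and $|v|_{\rho_1}\leq p^{C\Lambda}$. Now apply \eqref{frob}.

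(3) \emph{The function $\lambda\mapsto\ell(\lambda,\rho_2)$ is nonincreasing.} Write $v=v^++v^-$, where $v^-$ collects the negative powers of $\zeta$. The first $K^2\Lambda$ Taylor coefficients of $v$ at $T_0$ have no such powers, so $v^-$ is divisible by $(T-T_0)^{K^2\Lambda}$. Fix $\lambda$. As a function of $\lg\rho$, the logarithm of the norm of $v^-$ is the sum of $K^2\Lambda\max(\lg\rho,\lg\rho_1)$ and a convex function. At $\rho_2$ it lies at least $cK^2\Lambda$ below its chord over $[r_m,r_{m+2}]$. At the two ends it is at most $\ell(\lambda,\rho_2)+CK\Lambda$, by Lemma \ref{growth}(i). For $K$ large, $v^-$ is therefore smaller than $v$ at $(\lambda,\rho_2)$. So $v$ has the same norm there as $v^+$, and the norm of $v^+$ is nonincreasing in $\lambda$.

Combining these estimates with \eqref{frob} gives
$$n_0K\Lambda\leq\ell(K\Lambda,\rho_2)-\ell(K\Lambda,\rho_1)+C\leq C\Lambda ,$$
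which is absurd for $K$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Let $W$ be the polydisc $|u|,|b|\leq\eta\varrho$. By Lemma \ref{index}(i), the projection $\pi:\cS\rightarrow W\times\Gm$ is finite. Indeed, over each closed annulus of $\Gm$, the coordinate $z$, rescaled to have norm $1$ on $U$, is topologically nilpotent on $\cS$ (see \cite[\S6.3]{BGR}). As $|\alpha|$ is bounded on $\cS$, the map $\pi$ is not surjective. So $\dim\cS\leq\dim W=\dim U-1$.

Let $\Omega$ be an irreducible component of dimension $\dim W$. In the coordinate $Y=\alpha^{-1}$, its image $\pi(\Omega)$ is a closed hypersurface of $W\times\mathbb A^1$ which does not meet $Y=0$. It is the zero locus of an entire series
$$Q=1+Q_1Y+Q_2Y^2+\cdots,\qquad Q_i\in\OO(W).$$
To see this, note that each ring $\OO(W\times\{|Y|\leq p^j\})$ is factorial, and that the equations normalized to have constant term $1$ converge as $j\rightarrow\infty$.

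Suppose that $Q$ is not a polynomial. By Baire's theorem there is a dense set of points of $W(L)$ at which $\kappa\notin\Z$ and no nonzero $Q_i$ vanishes. Over such a point $Q$ has infinitely many zeros. So $\Omega$ has infinitely many points there, and their coordinates $z$ are distinct by Lemma \ref{growth}(iii). A function on $U$ which vanishes on $\Omega$ then vanishes on the whole fibre of $U$. It does so for a Zariski-dense set of fibres, hence is zero. So $\Omega$ has Zariski-dense image.

It remains to bound the slopes on the components for which $Q$ is a polynomial. Let $N$ be its degree.

We first show that $Q_N$ is a unit. If not, choose a disc in $W$ through a zero of $Q_N$, on which $u$ is not constant and $Q_N$ is not identically zero. Above this disc, the monic equation $\alpha^NQ(\alpha^{-1})=0$ has a branch, parametrized by a disc $\Delta$, along which $\alpha$ vanishes exactly at the origin. The pullback of $\Omega$ to $\Delta\setminus\{0\}$ is finite and surjective. The characteristic polynomial of $z$ on the normalization of its one-dimensional part has bounded coefficients, so it extends to $\Delta$. A branch of its zero locus above the origin contradicts Proposition \ref{proper}.

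Thus $\Omega$ is finite over $W$ and $\alpha$ is a unit on it. In particular its slopes are bounded. Let $H$ be the normalization of a component of $\Omega\cap\{b=0\}$ which dominates the disc $|u|\leq\eta\varrho$. It is finite and flat over this disc. The norm of $\alpha$ is a unit on the disc, so it has constant valuation. In other words, the sum of the slopes in a fibre of $H$, counted with multiplicities, does not depend on the fibre.

Fix $u_1,u_2\in\cW$ with $|u_1|<|u_2|$, independently of $\Omega$, and put $4\epsilon=c(u_1)-c(u_2)>0$. As $\cW$ is connected, Lemma \ref{index}(iii) shows that the fibres of $H$ over $u_1$ and $u_2$ carry the same multiset of indices. Summing over this multiset, Proposition \ref{slope} gives
$$0\geq\sum_n\big(4\epsilon n-2\epsilon|n|-C\big).$$
So some index is bounded by a constant independent of $\Omega$. By Proposition \ref{slope} again, $\Omega$ meets the set
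$$\{(y,\alpha)\in\cS:\ u=u_1,\ b=0,\ \val(\alpha)\leq C\}.$$
By Lemma \ref{growth}(i) this set is quasi-compact, so it meets only finitely many irreducible components of $\cS$. There are thus finitely many components with $Q$ a polynomial, and each has bounded slopes. \hfill$\Box$

\section{The leaves of a versal family}\label{leaves}

\subsection{Deforming part of a flag}
A family $D$ of rank $d$ is \emph{versal} if its base is smooth and $\KS$ is surjective at every point. Fix such a family.

\begin{definition}
A marked point is a point $x$ together with a triangulation $\cF=(\cF_i)_{0\leq i\leq d}$ of $D_x$, with $\cF_i/\cF_{i-1}\simeq\Ro(\delta_i)$, such that $\delta_i=\iota^{k_i}$ on $\Z_p^\times$ for some integers $k_i$, and $\delta_i(p)/\delta_j(p)\notin p^\Z$ for $i\neq j$. It is dominant if $k_1>\dots>k_d$.
\end{definition}

At a marked point, every torsion-free subquotient of $\ad D_x$ is a successive extension of modules $\Ro(\iota^n\delta_i/\delta_j)$. By (F3) its $H^2$ vanishes, and so does its $H^0$ if only pairs $i\neq j$ occur. In particular $H^1$ takes surjections between such subquotients to surjections.

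For a nonempty interval $I=[a,b]\subset[1,d]$, the \emph{$I$-flag} is the partial flag formed by the $\cF_j$ with $j<a$ or $j\geq b$. Its graded pieces are $D_I=\cF_b/\cF_{a-1}$ and the $\Ro(\delta_j)$ for $j\notin I$. Let $\gp_I\subset\ad D_x$ be its stabilizer. Then $H^1(\gp_I)$ is a subspace of $H^1(\ad D_x)$. The next lemma is an analytic form of the deformation theory of \cite{BC,Ch1}.

\begin{lemma}\label{para}
There is a smooth germ $Y_I=Y_I(x,\cF)$ of closed subspace at $x$, of codimension $\binom d2-\binom{|I|}2$, with the following properties.
\begin{itemize}
\item[(i)] The $I$-flag extends uniquely to a flag of subfamilies over $Y_I$. Every reduced germ at $x$ over which it extends is contained in $Y_I$.
\item[(ii)] $T_xY_I=\KS^{-1}(H^1(\gp_I))$. In particular $T_xY_I$ surjects onto $H^1(\ad D_I)\oplus\bigoplus_{j\notin I}H^1(\Ro)$.
\end{itemize}
\end{lemma}

\begin{proof}
This is clear for $I=[1,d]$. We remove one endpoint of $I$ at a time, and by duality it suffices to remove $a$. Let $E$ be the family over $Y_I$ which extends $D_I$, and let $n$ be its rank. Put $E'=\Hom(\Ro(\delta_a),E_x/\Ro(\delta_a))=\gp_I/\gp_{[a+1,b]}$. Let $\mathcal T$ be the space of characters $\delta$ of $\Q_p^\times$, whose tangent spaces are $H^1(\Ro)$.

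The cohomology of $E_x(\delta_a^{-1})$ has dimensions $1,n+1,0$. By (F1), near $(x,\delta_a)\in Y_I\times\mathcal T$ the cohomology of $E(\delta^{-1})$ is computed by a map $\OO\rightarrow\OO^{n+1}$. Let $Y'$ be its zero locus. The derivative of this map is the obstruction to deforming the eigenvector, with values in the middle term of
$$0\longrightarrow H^1(\Ro)\longrightarrow H^1(E_x(\delta_a^{-1}))\longrightarrow H^1(E')\longrightarrow0 .$$
It sends $T_{\delta_a}\mathcal T$ isomorphically onto the first term. It induces on $T_xY_I$ the composite $T_xY_I\rightarrow H^1(\gp_I)\rightarrow H^1(E')$, which is surjective. So $Y'$ is smooth, and its germ embeds in $Y_I$ with codimension $n-1$ and with the required tangent space.

Over $Y'$ we have an eigenvector extending the given one. At $x$ it has no zero on a closed fundamental annulus for $\varphi$. This persists near $x$, and then holds on all the outer annuli by applying $\varphi$. So the eigenvector generates a subfamily with locally free quotient. Conversely, by (F2), any extension of the line over a reduced germ defines a map from that germ to $Y'$. This gives the remaining assertions of (i).
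\end{proof}

For $|I|=1$ the whole flag deforms. We call this germ the \emph{leaf} of $(x,\cF)$, and represent it by a small polydisc $F$ on which $\delta_i(p)/\delta_j(p)\notin p^\Z$ for $i\neq j$. By (ii), the map given on $F$ by the restrictions of the $\delta_i$ to $\Z_p^\times$ is smooth. So the dominant marked points are Zariski-dense in $F$. Moreover, for each $a$, every one of them is a limit of others for which $k_a-k_{a+1}\rightarrow\infty$.

By a \emph{representative} of $Y_I$ we mean a smooth connected affinoid $Y$ representing this germ, over which the $I$-flag is defined. A marked point $(y,\cF')$ is \emph{adapted} to $Y$ if $y\in Y$ and its $I$-flag is the one carried by $Y$. In that case $Y$ also represents $Y_I(y,\cF')$, by (i) and equality of dimensions. So $Y$ contains the germs $Y_{I'}(y,\cF')$ for $I'\subset I$, and marked points adapted to small representatives of these germs are adapted to $Y$. The Zariski closure in $Y$ of such a germ is irreducible, and does not depend on the representative.

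\subsection{Twins}
Let $(x,\cF)$ be dominant, with $D_{[a,a+1]}$ non-split, and put $k=k_a-k_{a+1}$. Lemma \ref{twin} gives a second triangulation $\cF'$, which differs from $\cF$ only in the term $\cF'_a$. It is again a marked point, with $\delta'_a=\iota^k\delta_{a+1}$ and $\delta'_{a+1}=\iota^{-k}\delta_a$. We call it the \emph{$a$-twin} of $(x,\cF)$.

\begin{prop}\label{dense2}
Let $(x,\cF)$ be a marked point, $Y$ a representative of $Y_{[a,a+1]}$, and $F\subset Y$ its leaf. The dominant points of $F$ which have an $a$-twin whose leaf is Zariski-dense in $Y$ form a Zariski-dense subset of $F$.
\end{prop}

\begin{proof}
Let $E$ be the rank $2$ graded piece over $Y$. The locus in $F$ where $E$ splits is the locus where $H^0(E(\delta_{a+1}^{-1}))\neq0$, so it is Zariski-closed. Suppose it is all of $F$. Then $E$ splits as a family over a nonempty Zariski-open subset. At a marked point of this subset, the tangent vectors to $F$ give only diagonal classes in $H^1(\ad E)$. This contradicts Lemma \ref{para}(ii), since $H^1(\Ro(\delta_a/\delta_{a+1}))\neq0$.

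So every nonempty Zariski-open subset of $F$ contains a dominant point $x'$ at which $E$ is non-split. Theorem \ref{thmC} applies to $E$ on $Y$ at $x'$, and gives $U$, $\cS$ and $s_0$. Choose dominant points $x_\nu\in F$ tending to $x'$, with $k_a-k_{a+1}\rightarrow\infty$. For large $\nu$ they lie in $U$ and in the given open subset, and $E_{x_\nu}$ is non-split. The leaf $F_\nu$ of the twin has codimension one in $Y$.

On $F_\nu$, the characters $\delta'_a$ and $\delta_{y,\alpha}$ have the same restriction to $\Z_p^\times$. Indeed both agree with $\delta_a$ at $x_\nu$, and both have weight $\kappa_1$. So $y\mapsto(y,\delta'_a(p))$ maps $F_\nu$ onto a Zariski-dense subset of an irreducible component of $\cS$ of dimension $\dim U-1$. The slope at $x_\nu$ is $k_a-k_{a+1}+\val(\delta_{a+1}(p))$, which exceeds $s_0$ for large $\nu$. Then $F_\nu$ is Zariski-dense in $U$, hence in $Y$.
\end{proof}

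\begin{lemma}\label{span}
Let $I=[a,b]$ with $b\geq a+2$. Let $(x,\cF)$ be dominant with an $a$-twin $\cF'$, and denote by $\gp'$ the stabilizers attached to $\cF'$. Then
$$H^1(\gp_I)=H^1(\gp_{[a,b-1]})+H^1(\gp_{[a+1,b]})+H^1(\gp'_{[a+1,b]}).$$
\end{lemma}

\begin{proof}
Put $N=\Hom(\Ro(\delta_a),\Ro(\delta_b))$. The sum $\gp_{[a,b-1]}+\gp_{[a+1,b]}$ is the kernel of the map $\gp_I\rightarrow N$ which takes the corner entry of the block $D_I$. So the first two terms on the right span the kernel of $H^1(\gp_I)\rightarrow H^1(N)$. It suffices to show that the third term surjects onto $H^1(N)$.

An element of $\gp'_{[a+1,b]}$ induces a map $\cF_b/\cF'_a\rightarrow\Ro(\delta_b)$, and every such map arises. Its corner entry is the restriction of this map to $\Ro(\delta_a)$. By Lemma \ref{twin}, $\Ro(\delta_a)$ maps onto $t^k(\cF_{a+1}/\cF'_a)$. So the image of $\gp'_{[a+1,b]}$ in $N$ is $t^kN$, and $H^1(\gp'_{[a+1,b]})$ surjects onto $H^1(t^kN)$. The graded pieces of $N/t^kN$ have weights $k_b-k_a+j$ for $0\leq j<k$, which are negative by dominance. By (F3), $H^1(t^kN)\rightarrow H^1(N)$ is an isomorphism.
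\end{proof}

\subsection{Proof of Theorem B}
Theorem B is the case $I=[1,d]$ of the following statement.

\begin{thm}
Let $(x,\cF)$ be a marked point and $Y$ a representative of $Y_I(x,\cF)$. Some marked point adapted to $Y$ has a leaf which is Zariski-dense in $Y$.
\end{thm}

\begin{proof}
We use induction on $|I|$. The case $|I|=1$ is trivial, and the case $|I|=2$ is Proposition \ref{dense2}. Let $I=[a,b]$ with $b\geq a+2$. Among the Zariski closures in $Y$ of the leaves of adapted marked points, choose one, $Z$, of maximal dimension. Call an adapted marked point \emph{maximal} if the closure of its leaf is $Z$. For this it is enough that the closure contain $Z$.

Let $(y,\mathcal G)$ be maximal and let $I'\subsetneq I$ be an interval. We claim that
\begin{equation}\label{contain}
Y_{I'}(y,\mathcal G)\subset Z .
\end{equation}
Take a small representative $Y'\subset Y$. By induction, some leaf adapted to $Y'$ is dense in $Y'$. Its closure in $Y$ contains $Y'$, hence the leaf of $(y,\mathcal G)$, hence $Z$. By maximality this closure is $Z$, which proves the claim.

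Now let $F$ be the leaf of a maximal point. It is dense in $Z$, so it meets the smooth locus of $Z$. By Proposition \ref{dense2} there is a dominant point $(y,\mathcal G)$ of $F$, smooth on $Z$, with an $a$-twin $(y,\mathcal G')$ whose leaf is dense in a space containing $F$. Both $(y,\mathcal G)$ and $(y,\mathcal G')$ are then maximal. By \eqref{contain}, $Z$ contains the three germs
$$Y_{[a,b-1]}(y,\mathcal G),\qquad Y_{[a+1,b]}(y,\mathcal G),\qquad Y_{[a+1,b]}(y,\mathcal G').$$
By Lemmas \ref{para}(ii) and \ref{span}, their tangent spaces span $T_yY$. As $Z$ is smooth at $y$, we get $\dim Z=\dim Y$, so $Z=Y$.
\end{proof}

\section{Proof of Theorem A}

We return to the notation of the introduction. The cyclotomic character has Hodge--Tate weight $-1$, so Hodge--Tate weights are the negatives of our Sen weights.

\subsection{From $\fg$-modules to Galois representations}
By Emerton and Gee \cite[Thm. 6.4.4]{EG}, $X$ has a crystalline point. By Kisin \cite{Ki1}, the crystalline points with the same Hodge--Tate weights form a smooth closed subspace $X^{\rm cr}$, which carries a family of filtered $\varphi$-modules, and whose Artinian points are the crystalline lifts with these weights. Deform $\varphi$ arbitrarily over $L[\varepsilon]/(\varepsilon^n)$, keeping the filtration fixed. The result is a successive extension of admissible modules, so it comes from a point of $X^{\rm cr}$. Hence no nonzero polynomial in the coefficients of the characteristic polynomial of $\varphi$ vanishes identically near our point. The valuations of the eigenvalues $\varphi_i$ are locally bounded. So there is a crystalline point $x$ with $\varphi_i/\varphi_j\notin p^\Z$ for $i\neq j$ (compare \cite[\S4]{Ch2}). Any refinement makes $x$ a marked point \cite[\S2.4]{BC}.

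The adjoint representation at $x$ has trivial $H^2$. So $x$ has a smooth connected affinoid neighbourhood $Y$ in $X$, over which the universal representation defines a family of $\fg$-modules \cite{BeCo,KPX}. At every point, the tangent space of $X$ is the space of $1$-cocycles of the adjoint representation. This family is therefore versal.

Theorem B gives a leaf $F$ which is Zariski-dense in $Y$, hence in the irreducible space $X$. The dominant marked points are Zariski-dense in $F$, and they are crystalline by \cite[Lemme 3.15]{Ch2}. This proves Theorem A. \hfill$\Box$

\subsection{Proof of the corollary}
The $\delta_i(p)$ are units on the polydisc $F$, so they have constant valuations $s_i$. At a dominant point, $h_i=-k_i$ and $\varphi_i=p^{h_i}\delta_i(p)$. This gives (i). The characters $\delta_i$ lift $F$ to the trianguline variety, and any irreducible component containing this lift satisfies (ii).

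For (iii), note that $R$ injects into $\OO(X)$, hence into $\OO(F)$. Its elements are power-bounded, so we get a continuous injection $R\rightarrow\OO_L\langle T_1,\dots,T_n\rangle$. It suffices to find a point of $(p\OO_{\mathbb C_p})^n$ at which no nonzero element of $\OO_L[[T_1,\dots,T_n]]$ vanishes.

The nonzero elements form a countable union of compact sets $\Sigma$. For each $\Sigma$, the set of points where no element of $\Sigma$ vanishes is open. We check that it is dense. View the elements of $\Sigma$ as series in $T_2,\dots,T_n$ with coefficients in $\OO_L[[T_1]]$. By compactness there is an $M$ such that each of them has a nonzero coefficient with at most $M$ zeros in $p\OO_{\mathbb C_p}$. In any given disc, choose for $T_1$ an algebraic number of degree $>M$ over $L$. Then $\Sigma$ specializes to a compact set of nonzero series in $n-1$ variables, and we continue by induction. Baire's theorem now provides the point. \hfill$\Box$

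\subsection{Which leaves are dense?}
Some leaves are not. If $\val(\delta_1\cdots\delta_i(p))=0$ for some $i<d$, then $\cF_i$ is \'etale, and the leaf lies in the proper closed subset of reducible representations. We expect this to be the only obstruction.

\begin{conj}\label{conj}
The leaf of a marked point of $X$ is Zariski-dense in $X$ if $\val(\delta_1\cdots\delta_i(p))>0$ for all $1\leq i<d$.
\end{conj}

The local method of this paper cannot prove this, because any given leaf is a closed subspace of a small enough neighbourhood of each of its points. Leaves of small slope would have to be followed over large regions of weight space.

\end{document}
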